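# Two Lieb–Liniger gases coupled by tunnelling. Convergence to the quantum sine-Gordon model at arbitrary repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two identical one-dimensional Bose gases with contact repulsion on a ring of length $L$, which exchange particles with amplitude $J$. The density and the strength of the repulsion are fixed and arbitrary, and $K$ denotes the corresponding Luttinger parameter. We prove that if $L\to\infty$ and $JL^{2-1/(2K)}$ has a finite limit, then the rescaled many-body Hamiltonian converges in the norm resolvent sense. The limit is the quantum sine-Gordon Hamiltonian on a circle at $\beta^2=2\pi/K$, plus a decoupled free massless boson. This establishes, in the finite-size scaling regime, the description proposed by Gritsev, Polkovnikov and Demler.

**Summary of contents**

- Section 1 introduces the microscopic model, the limiting field theory and the notation.
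- Section 2 collects the results on a single gas that are used without proof.
- Section 3 describes the strategy.
- Section 4 proves an energy bound for the Bose field and deduces the main result, Theorem 4.7.
- The Appendix (Section 5) contains the proofs of three lemmas.

## 1 Two Bose gases coupled by tunnelling

Two parallel quasi-condensates separated by a thin barrier are the standard laboratory realization of the sine-Gordon model. Gritsev, Polkovnikov and Demler [GPD] argued that their relative phase is a quantum sine-Gordon field with $\beta^2=2\pi/K$, and that their total phase decouples. This description underlies the interpretation of experiments such as [Sch]; see [NE] for a discussion of its range of validity.

The derivation replaces each gas by a Luttinger liquid [Ha] and each Bose field by a vertex operator, and then adds the tunnelling term. To our knowledge it has not been justified for any value of the repulsion. No exact solution of the coupled system is known.

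The sine-Gordon theory itself has a long rigorous history; see [Fr], [BFM], [BW]. It has also been obtained from dimer models at the free fermion point $\beta^2=4\pi$ [Ma].

The results closest to ours concern a single Lieb–Liniger gas. The large-volume behaviour of individual form factors was found in [Sl], [Ko1], [KKMST], [SPCI]. In [KM] such limits are organized into free boson vertex operators. Summing them over all states requires further hypotheses on the form factor series; see [Ko2]. Limits of individual matrix elements do not control a relevant perturbation. In our case the norm of the tunnelling term exceeds the level spacing by a positive power of $L$.

### 1.1 The Hamiltonian $H_J$ and the Hamiltonian $H_\infty$

Let $\mathcal F_L$ be the bosonic Fock space over $L^2(\mathbb R/L\mathbb Z)$, with field $\psi$, particle number $N$ and momentum $P$. For $0<c<\infty$ the Lieb–Liniger Hamiltonian [LL] is
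$$H=\int_0^L\big(\partial\psi^*\partial\psi+c\,\psi^{*2}\psi^2\big)\,dx .$$
By scaling we take the density equal to one, and $L\in\mathbb N$. On the subspace $\mathcal H_L\subset\mathcal F_L\otimes\mathcal F_L$ where $N_1+N_2=2L$, we consider
$$H_J=H\otimes1+1\otimes H-J\int_0^L(\psi_1^*\psi_2+\psi_2^*\psi_1)\,dx .\tag{1.1}$$
The sound velocity $v$ and the Luttinger parameter $K>1$ are defined in (2.2). We set
$$h=\frac1{4K},\qquad \beta^2=\frac{2\pi}K .$$

**Definition 1.1.** Let $a_l,\bar a_l,b_l,\bar b_l$ ($l\in\mathbb Z\setminus\{0\}$) be four commuting families of oscillators in the Fock representation, with $[a_l,a_{l'}]=l\delta_{l,-l'}$ and $a_l^*=a_{-l}$. Let $n$ be multiplication by the variable on $\ell^2(\mathbb Z)$, and let $e^{i\beta\varphi_0}$ raise $n$ by one. For a winding number $\omega\in\mathbb Z$ and $s\in[0,2\pi]$ put
$$\varphi(s)=\varphi_0+\frac{\omega s}\beta+\frac i{\sqrt{4\pi}}\sum_{l\ne0}\frac{a_le^{ils}+\bar a_le^{-ils}}l,\qquad \Pi(s)=\frac{\beta n}{2\pi}+\frac1{\sqrt{4\pi}}\sum_{l\neq0}(a_le^{ils}+\bar a_le^{-ils}).$$
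The sine-Gordon Hamiltonian with coupling $g\in\mathbb R$ is the form sum
$$H^\omega_{SG}=\frac{\beta^2n^2}{4\pi}+\frac{\pi\omega^2}{\beta^2}+\sum_{l>0}(a_{-l}a_l+\bar a_{-l}\bar a_l)-\frac g\pi\int_0^{2\pi}:\!\cos\beta\varphi(s)\!:ds .$$
On the corresponding direct sum $\mathcal H_\infty$ we define
$$H_\infty=\bigoplus_{m_1,m_2\in\mathbb Z}\Big[H_{SG}^{m_2-m_1}+\frac K2(m_1+m_2)^2+\sum_{l>0}(b_{-l}b_l+\bar b_{-l}\bar b_l)\Big].\tag{1.2}$$

The form bound needed in this definition follows from (4.12) below.

Theorem 4.7 states that $H_J$, shifted by a constant and measured in units of $2\pi v/L$, converges to $H_\infty$ when $JL^{2-2h}$ converges. Corollary 4.8 gives the convergence of the energy levels and of the dynamics. There is no smallness condition on $c$ or $g$. We do not treat the limit $L\to\infty$ at fixed $J$.

**Notation**

1. $A\lesssim B$ means $A\le CB$. Constants may depend on $c$ and on other fixed parameters, but never on $L$, which is assumed large.
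2. $\rho(f)=\int f\psi^*\psi$, and $\bar f$ is the mean of $f$ over the ring.
3. For $k=2\pi l/L$ we put $\rho_l=\sum_ie^{-ikx_i}$ and $j_l=\frac12\sum_i\{e^{-ikx_i},-i\partial_{x_i}\}$.
4. A real function $U$ on the ring is *of scale* $\tau$ if $|U(x)|+\tau|U'(x)|\lesssim(1+x^2/\tau^2)^{-1}$ for $|x|\le L/2$.
5. A *finite vector* of a limiting Hilbert space is a finite combination of eigenvectors of the free Hamiltonian.

## 2 The Lieb–Liniger gas: Review of results

### 2.1 Bethe equations and dressed quantities

The following facts are taken from [LL], [YY], [Do] and [KBI, Ch. I].

Let $\theta(t)=2\arctan(t/c)$. For each set $I=\{I_1<\dots<I_N\}\subset\mathbb Z+\frac{N+1}2$ there is a unique solution $\lambda_1<\dots<\lambda_N$ of
$$\xi_\lambda(\lambda_j)=I_j,\qquad \xi_\lambda(t):=\frac1{2\pi}\Big(Lt+\sum_k\theta(t-\lambda_k)\Big).\tag{2.1}$$
The associated normalized Bethe vectors form an orthonormal basis of $\mathcal F_L$. Their energy is $\sum\lambda_j^2$ and their momentum is $\sum\lambda_j=\frac{2\pi}L\sum I_j$.

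For $q>0$ define $f^{\rm dr}$ by
$$f^{\rm dr}(t)=f(t)+\frac1{2\pi}\int_{-q}^q\theta'(t-s)f^{\rm dr}(s)\,ds .$$
For every $\mu>0$ there is a unique $q$, smooth in $\mu$, such that $\varepsilon=(t^2-\mu)^{\rm dr}$ vanishes at $\pm q$. Put $Z=1^{\rm dr}>1$. The pressure $p(\mu)=-\frac1{2\pi}\int_{-q}^q\varepsilon$ satisfies $p'(\mu)=\frac1{2\pi}\int_{-q}^qZ$. We fix $\mu$ by $p'(\mu)=1$ and set
$$v=\varepsilon'(q)/Z(q),\qquad K=Z(q)^2.\tag{2.2}$$
Since $\varepsilon'=(2t)^{\rm dr}$ and $\theta'(t-s)\ge\theta'(t+s)$ for $s,t\ge0$, we have $\varepsilon'(t)\ge2t$ for $t\ge0$. Hence $\varepsilon$ has the sign of $t^2-q^2$, and $|\varepsilon(t)|\ge|t^2-q^2|$.

A *label* $e=(n,m,\pi^+,\pi^-)$ consists of two integers and two partitions, whose sizes we denote by $\ell_\pm$. For large $L$ it specifies the Bethe vector, again denoted by $e$, with
$$N=L+n,\qquad I_j=j-\tfrac{N+1}2+m+\pi^+_{N+1-j}-\pi_j^-,\qquad P=\tfrac{2\pi}L(Nm+\ell_+-\ell_-).\tag{2.3}$$
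We write $e_{n,m}$ when both partitions are empty.

### 2.2 Form factors

Let $\lambda$ and $\nu$ be Bethe roots with $N$ and $N'$ particles. Define
$$\Theta_{jk}=\theta'(\lambda_j-\lambda_k),\qquad G_\lambda={\rm diag}(2\pi\xi'_\lambda(\lambda_j))-\Theta,$$
$$w_j=\frac{\prod_k(\nu_k-\lambda_j)}{\prod_{k\ne j}(\lambda_k-\lambda_j)},\qquad y=\Theta w,\qquad M={\rm diag}(y)-{\rm diag}(w)\Theta,$$
$$\mathcal C(\lambda,\nu)=\frac{\prod_{j<k}|\lambda_j-\lambda_k|\prod_{j<k}|\nu_j-\nu_k|}{\prod_{j,k}|\lambda_j-\nu_k|}.$$
Take $O=\psi(0)$ if $N'=N-1$. Take $O=\psi^*\psi(0)$ if $N'=N$ and the two momenta differ. In both cases
$$|\langle\nu,O\lambda\rangle|^2=\frac{\prod_{j<k}((\lambda_j-\lambda_k)^2+c^2)}{\prod_{j<k}((\nu_j-\nu_k)^2+c^2)}\;\frac{\mathcal C(\lambda,\nu)^2\det(M+w\mathbf 1^T)^2}{\det G_\lambda\det G_\nu}.\tag{2.4}$$
These are the formulae of [Sl] and [KKS], as written in [DP, (2.8)–(2.14)] and [CCS, (38)–(41)].

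To pass from the notation of those papers to (2.4), consider
$$R(z)=\frac{\prod_k(\nu_k-z)}{\prod_k(\lambda_k-z)}=\delta_{N,N'}+\sum_k\frac{w_k}{\lambda_k-z},\qquad V_j=R(\lambda_j-ic).\tag{2.5}$$
The partial fraction expansion gives $y_j=-2\,{\rm Im}\,V_j$. The cited formulae contain $\det(M+wz^T)/(z\cdot w)$ for a particular vector $z$. This ratio does not depend on $z$, because $Mw=0$ and $\mathbf 1^TM=0$. Finally, $\sum w_j$ equals $1$ in the first case and the momentum transfer in the second.

## 3 Scaling limit of $H_J$: Outline of the proof

The main difficulty is to show that states of energy much larger than $1/L$ do not contribute. The proof has four steps.

1. Near its minima, the energy–momentum spectrum of one gas lies above the sound cone. This is Landau's criterion. We apply it to states twisted by $e^{i\rho(f)}$, as in [LSM]. The result is an operator inequality which bounds the density by the energy, with the exact compressibility as its constant (Proposition 4.4).
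2. We insert this inequality into the complex rotation method of McBryan and Spencer [MS], [KT], using time-dependent exponential weights in the manner of [Da]. On energies below $E$ the field $\psi(0)$ then has norm $O(E^h)$, with no loss in the exponent (Proposition 4.5).
3. This bound lets us pass to the limit in the exact commutators of $\psi$ with the density and the current. The limiting relations determine a vertex operator (Proposition 4.6).
4. Since $2h<\frac12$, the rescaled tunnelling term is form-compact, uniformly in $L$. Convergence of its matrix elements then implies convergence of the resolvents.

Formula (2.4) is used only for states with fixed labels. No form factor series has to be summed.

## 4 Rigorous construction of the scaling limit

For a sufficiently large constant $C_0$ we define on $\mathcal F_L$
$$\mathsf H=H-\mu N+p(\mu)L+C_0/L,\qquad \mathcal K_L=\frac L{2\pi v}\mathsf H .$$

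**Lemma 4.1.**

1) *On a ring of any length $L'$, and for $\mu'$ near $\mu$, one has $H-\mu'N\ge-p(\mu')L'-C/L'$. In particular $\mathcal K_L\ge1$.*

2) *One has $vK=2\pi$. For each label $e$, the eigenvalue of $\mathcal K_L$ tends to*
$$\kappa_e=\kappa_0+\frac{n^2}{4K}+Km^2+\ell_++\ell_-,$$
*where $\kappa_0$ is a constant. For each $R$, the Bethe vectors with $\mathcal K_L\le R$ have labels in a finite set independent of $L$.*

3) *There is $\delta_0>0$ such that $|N-L|\lesssim\sqrt{EL}$ on the subspace $\mathsf H\le E$, for $E\le\delta_0$.*

4) *In the $N$-particle sector, for $a\in\frac LN\mathbb N$ with $a\ge2v/\delta_0$,*
$$v\,|e^{iaP}-1|\le a\,(1+C/a)\,\mathsf H.\tag{4.1}$$

5) *For $e_{n,0}$ one has $\xi_\lambda(\pm q)=\pm\big(\frac N2-\frac n{2\sqrt K}\big)+O(1/L)$.*

***Outline of the proof.*** An exact identity expresses the energy as that of free fermions with a state-dependent dispersion. Property 2) is the classical finite-size spectrum [KBI]. The uniform bounds are proved in Section 5.1.

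**Lemma 4.2.**

1) *Fix labels $e,e'$ and $l\ne0$. Then $\langle e',\rho_le\rangle=O(L^{1-r})$, where $r$ is the number of quantum numbers of $e$ that do not occur in $e'$.*

2) *There is $\mathcal A\in(0,\infty)$ such that $L^h|\langle e_{n-1,0},\psi(0)e_{n,0}\rangle|\to\mathcal A$ for every $n$.*

***Outline of the proof.*** Both statements follow from (2.4). Asymptotics of the second kind appear in [Ko1], [SPCI]. We include a proof in Section 5.2 because we need $\mathcal A\neq0$.

**Lemma 4.3.** *One has $\psi^*\psi(x)\lesssim\mathsf H+1$. If $U$ is of scale $\tau\in[1,L]$, then*
$$\rho(|U|)^2\lesssim\tau^2(\mathsf H+1),\qquad\pm\Big(\rho(U)-\int U\Big)\lesssim\tau^{2/3}(\mathsf H+1).\tag{4.2}$$

***Outline of the proof.*** We localize the particles and apply Lemma 4.1, 1) to each piece; see Section 5.3.

The next proposition is a sharp version of (4.2) for weak potentials. Put $\delta=1/24$.

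**Proposition 4.4.** *Let $\tau_0\le\tau\le L$, with $\tau_0$ sufficiently large. Assume that $\tau u$ and $\tau^2u'$ are of scale $\tau$. In each sector with $|N-L|\lesssim L/\tau$,*
$$\rho(u-\bar u)\le(1+C\tau^{-\delta})\mathsf H+\frac1{v^2}\int u^2+C\tau^{-1-\delta}.\tag{4.3}$$

*Proof.* The operators in (4.3) are real, so it suffices to test on a real unit vector $\Psi$. Write $\langle\cdot\rangle$ for the expectation in $\Psi$, and put $\mathcal E=\langle\mathsf H\rangle+1/\tau$.

Let $f$ be periodic with $f'=u-\bar u$, and let $\Phi_t=e^{it\rho(f)}\Psi$ with $t=O(1)$. Since $\Psi$ is real and $|\bar u|\lesssim1/L$, (4.2) gives
$$\langle\Phi_t,\mathsf H\Phi_t\rangle=\langle\mathsf H\rangle+t^2\langle\rho(f'^2)\rangle\le\langle\mathsf H\rangle+t^2\!\int u^2+C\tau^{-1/3}\mathcal E\lesssim\mathcal E.\tag{4.4}$$

Choose $a,b\in\frac LN\mathbb N$ with $a\asymp\tau^{1/12}$ and $b\asymp\tau^{1/6}$. Let $u_a(x)$ be the average of $u$ over $[x,x+a]$. Put $A_a=\rho(u_a-\bar u)$ and $T_a=e^{iaP}$, and likewise for $b$. Then
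$$T_a\Phi_t=e^{it\rho(f)}e^{itaA_a}T_a\Psi.\tag{4.5}$$

**STEP I)** By (4.1) and (4.4), both $\|(T_b-1)\Psi\|^2$ and $\|(T_b-1)\Phi_1\|^2$ are $O(b\mathcal E)$. By (4.5), so is $\|(e^{ibA_b}-1)\Psi\|^2$. Hence
$$\langle A_b^2\,1(|A_b|\le1/b)\rangle\lesssim\mathcal E/b.$$

**STEP II)** Let $\zeta^2+\tilde\zeta^2=1$ be a smooth partition of unity on $\mathbb R$, with $\zeta=0$ below $1/(2b)$, $\zeta=1$ above $1/b$, and derivatives $O(b)$. The IMS formula, the bound $\mathsf H\ge0$ and (4.2) give
$$\langle\zeta(A_b)\mathsf H\zeta(A_b)\rangle\le\langle\mathsf H\rangle+Cb^2\langle\rho(u_b'^2)\rangle\lesssim\mathcal E .$$
By (4.2) we also have $\pm A_b\lesssim\tau^{-1/3}(\mathsf H+1)$. Apply this to $\zeta(A_b)\Psi$. The constant term can be absorbed, because $\zeta(x)^2\le2bx\zeta(x)^2$ and $b\tau^{-1/3}$ is small. Treating negative values in the same way, we obtain
$$\langle|A_b|\,1(|A_b|>1/b)\rangle\lesssim\tau^{-1/3}\mathcal E.$$

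**STEP III)** Put $\mathsf m(x)=\min(x^2,|x|/a)$, so that $\mathsf m(x+x')\lesssim\mathsf m(x)+x'^2$. By (4.2), $(A_a-A_b)^2\lesssim b^2\tau^{-2}(\mathsf H+1)$. Together with Steps I and II this yields
$$a\langle\mathsf m(A_a)\rangle\lesssim\tau^{-1/12}\mathcal E.\tag{4.6}$$

**STEP IV)** Take $t=1/v$ and put $\mathsf s(x)=\frac va\sin\frac{ax}v$. Then $|\mathsf s(x)-x|\lesssim a\,\mathsf m(x)$ and $\mathsf s(x)^2\lesssim\mathsf m(x)$. Using (4.1), (4.5) and $\|(T_a-1)\Psi\|^2\lesssim a\mathcal E$, we find
$$(1+C/a)\langle\Phi_t,\mathsf H\Phi_t\rangle\ge\frac va{\rm Im}\langle\Phi_t,T_a\Phi_t\rangle=\langle\Psi,\mathsf s(A_a)T_a\Psi\rangle\ge\langle A_a\rangle-Ca\langle\mathsf m(A_a)\rangle-C\sqrt{a\langle\mathsf m(A_a)\rangle\mathcal E}.$$
By (4.6) the last two terms are $O(\tau^{-\delta}\mathcal E)$. Finally, (4.2) gives $|\langle\rho(u_a-u)\rangle|\lesssim a\tau^{-1/3}\mathcal E$. Inserting (4.4) proves (4.3). ∎

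**Proposition 4.5.** *For $1\le R\le L$,*
$$\big\|1(\mathcal K_L\le R)\,\psi(0)\,1(\mathcal K_L\le R)\big\|\lesssim(R/L)^h .\tag{4.7}$$

*Proof.* Put $S=L/R$. If $S$ is bounded, (4.7) follows from Lemma 4.3. Otherwise, by Lemma 4.1, 3), only sectors with $|N-L|\lesssim L/S$ occur, and we work in these sectors.

For $1\le s\le S$ and $\alpha=\pm v/(4\pi)=\pm2h$ define
$$\Gamma_s(x)=-\log\big|1-e^{2\pi(ix-vs)/L}\big|=\sum_{l\ge1}\frac{e^{-2\pi lvs/L}}l\cos\frac{2\pi lx}L,\qquad f_s=\alpha(\Gamma_s-\Gamma_S).$$
Then $f_S=0$ and $f_1(0)=\alpha\log S+O(1)$. Moreover $-\partial_sf_s=u-\bar u$, where
$$u(x)=\alpha\sum_{i\in\mathbb Z}\frac{v^2s}{v^2s^2+(x+iL)^2}.$$
The functions $su$, $s^2u'$ and $s^2f_s'^2$ are of scale $s$. By Parseval's identity,
$$\int f_s'^2+\frac1{v^2}\int u^2\le\frac{\pi\alpha^2}{vs}+\frac CL=\frac h{2s}+\frac CL .$$

By (4.2), $\rho(f_s'^2)\le\int f_s'^2+Cs^{-4/3}(\mathsf H+1)$. For large $s$, apply (4.3) to $(1+C's^{-\delta})u$ and divide by the prefactor. With $C'$ large enough, the coefficient of $\mathsf H$ becomes at most $1-s^{-\delta}$. Therefore
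$$\rho(f_s'^2)-\rho(\partial_sf_s)\le\mathsf H+\frac h{2s}+Cs^{-1-\delta}+\frac CL.\tag{4.8}$$
For bounded $s$ the left side is at most $\frac12\mathsf H+C$, by the first bound in (4.2). So (4.8) holds for all $s\in[1,S]$.

The real part of the form $e^{\rho(f)}\mathsf He^{-\rho(f)}$ is $\mathsf H-\rho(f'^2)$. Hence $\Psi_s=e^{\rho(f_s)}e^{-(S-s)\mathsf H}\Psi$ satisfies
$$-\frac d{ds}\log\|\Psi_s\|\le\frac h{2s}+Cs^{-1-\delta}+\frac CL.$$
From now on let $f=f_1$ with $\alpha=2h$. Integrating, for both signs of $\alpha$, we obtain
$$\|e^{\pm\rho(f)}e^{-(S-1)\mathsf H}\|\lesssim S^{h/2}.\tag{4.9}$$

Next let $\Xi_t=e^{\rho(f)}e^{-(S-1+t)\mathsf H}\Psi$ for $0\le t\le1$. Since $\rho(f'^2)\le\frac12\mathsf H+C$,
$$\frac d{dt}\|\Xi_t\|^2\le-\langle\Xi_t,\mathsf H\Xi_t\rangle+C\|\Xi_t\|^2 .$$
Lemma 4.3 and (4.9) then give $\int_0^1\|\psi(0)\Xi_t\|\,dt\lesssim S^{h/2}\|\Psi\|$.

Finally, $\psi(0)=e^{-f(0)}e^{-\rho(f)}\psi(0)e^{\rho(f)}$, so
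$$\Big\|e^{-(S-1)\mathsf H}\psi(0)\int_0^1e^{-(S-1+t)\mathsf H}dt\Big\|\lesssim S^{-2h}S^{h/2}S^{h/2}=S^{-h}.$$
Both functions of $\mathsf H$ on the left have uniformly bounded inverses on the subspace $\mathcal K_L\le R$. ∎

Choose phases so that $\langle e_{n-1,0},\psi(0)e_{n,0}\rangle>0$ and $e_{n,m}=e^{2\pi im\sum_ix_i/L}e_{n,0}$. Put $X_L=\mathcal A^{-1}L^h\psi(0)$. Let $\mathfrak h$ be the Hilbert space with the labels as an orthonormal basis.

The continuity equation reads $[\mathcal K_L,\rho_l]=-\frac{2l}vj_l$. By Lemma 4.2 and (4.7), the matrix elements of $\rho_l$, $j_l$ ($l\neq0$) and $X_L$ between fixed labels are therefore bounded. Every sequence $L\to\infty$ has a subsequence along which all of them converge.

**Proposition 4.6.** *Along such a subsequence, each sector $(n,m)$ of $\mathfrak h$ is the Fock space of oscillators $\alpha_l,\bar\alpha_l$, with vacuum $e_{n,m}$ and levels $\ell_+,\ell_-$. The limits of $\rho_l$ and $X_L$ are*
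$$\sqrt K(\alpha_l+\bar\alpha_{-l})\qquad\text{and}\qquad X=\mathsf S\,\exp\Big(-\sum_{l>0}\frac{\alpha_{-l}+\bar\alpha_{-l}}{2\sqrt K\,l}\Big)\exp\Big(\sum_{l>0}\frac{\alpha_l+\bar\alpha_l}{2\sqrt K\,l}\Big).\tag{4.10}$$
*Here $\mathsf S$ commutes with the oscillators and maps $e_{n,m}$ to $e_{n-1,m}$. Moreover $\|\mathcal K_L^{1/2}\rho_le\|\lesssim1$ for each label $e$ and each $l\ne0$.*

*Proof.* **STEP I) Energy bounds.** Let $f$ be $\cos(2\pi lx/L)$ or $\sin(2\pi lx/L)$, and let $\mathsf He=Ee$. Then
$$\langle\rho(f)e,(\mathsf H-E)\rho(f)e\rangle=\langle e,\rho(f'^2)e\rangle\lesssim1/L.$$

For the current, let $\phi_\epsilon$ be the flow of the vector field $f$. Let $U_\epsilon=e^{i\epsilon j(f)}$ be the unitary change of variables $x_i\mapsto\phi_\epsilon(x_i)$. With $\eta=\phi_\epsilon'\circ\phi_\epsilon^{-1}$,
$$\langle U_\epsilon e,HU_\epsilon e\rangle=\sum_i\big\|\big(\eta(x_i)\partial_i+\tfrac12\eta'(x_i)\big)e\big\|^2+2c\sum_{i<j}\langle e,\eta(x_i)\delta(x_i-x_j)e\rangle .$$
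Each derivative of $\eta$, in $\epsilon$ or in $x$, gains a factor $1/L$, and $\langle e,(H+N)e\rangle\lesssim L$. So the second $\epsilon$-derivative of this energy is $O(1/L)$, and
$$\sum_\pm\big\langle(U_{\pm\epsilon}-1)e,(\mathsf H-E)(U_{\pm\epsilon}-1)e\big\rangle\lesssim\epsilon^2/L.$$
Thus $(U_\epsilon-1)e/\epsilon$ converges in norm and weakly in the form domain, and $\langle j(f)e,(\mathsf H-E)j(f)e\rangle\lesssim1/L$.

Only finitely many Bethe vectors have $\mathsf H\le2E$, and the corresponding coefficients of $\rho_le$ and $j_le$ are bounded. We conclude that
$$\|\mathcal K_L^{1/2}\rho_le\|+\|\mathcal K_L^{1/2}j_le\|\lesssim1.\tag{4.11}$$

**STEP II) The oscillators.** By momentum conservation, the limit of $\rho_l$ preserves $(n,m)$ and lowers $\ell_+-\ell_-$ by $l$. By Lemma 4.2, 1), it changes only one of the two partitions. Hence it has the form $\sqrt K(\alpha_l+\bar\alpha_{-l})$, where $\alpha_l$ lowers $\ell_+$ by $l$ and preserves $\ell_-$, while $\bar\alpha_l$ does the reverse. The continuity equation and $vK=2\pi$ show that $j_l$ tends to $\frac\pi{\sqrt K}(\alpha_l-\bar\alpha_{-l})$.

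By (4.11) we may pass to the limit in
$$[\rho_l,\rho_{l'}]=0,\qquad[j_l,\rho_{l'}]=-\tfrac{2\pi l'}L\rho_{l+l'} .$$
The last expression tends to $2\pi l\delta_{l,-l'}$. Separating the terms according to their effect on $(\ell_+,\ell_-)$, we get
$$[\alpha_l,\alpha_{l'}]=[\bar\alpha_l,\bar\alpha_{l'}]=l\delta_{l,-l'},\qquad[\alpha_l,\bar\alpha_{l'}]=0 .$$
The oscillators with $l>0$ annihilate $e_{n,m}$. At each level, the Fock space generated from $e_{n,m}$ has dimension equal to the number of pairs of partitions. It is therefore the whole sector.

**STEP III) The field.** We have the exact identities
$$[\psi(0),\rho_l]=\psi(0),\qquad\langle e',[\psi(0),j_l]e\rangle=\big(P_e-P_{e'}-\tfrac{\pi l}L\big)\langle e',\psi(0)e\rangle .$$
The second follows by differentiating $\psi(0)U_\epsilon=\phi_\epsilon'(0)^{1/2}U_\epsilon\psi(\phi_\epsilon(0))$, which Step I permits.

Use (4.7) on dyadic energy shells below $L$, and Lemma 4.3 above $L$. This gives
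$$\|1(\mathcal K_L>R)\mathcal K_L^{-1/2}X_Le\|\lesssim R^{h-1/2}+L^{h-1/2},$$
and the same bound for $X_L^*$. With (4.11), we may pass to the limit in both identities. The block of $X$ from $(n,m)$ to $(n-1,m')$ thus satisfies, as a form on finite vectors,
$$[X,\alpha_l]=\gamma_+X,\qquad[X,\bar\alpha_l]=\gamma_-X,\qquad\gamma_\pm=\frac1{2\sqrt K}\pm\sqrt K(m-m').$$
These relations determine the block from its vacuum element $x_0$. It equals $x_0$ times the product of exponentials in (4.10), with $\gamma_\pm$ in place of $1/(2\sqrt K)$.

If $m'=m$, then $x_0=1$ by Lemma 4.2, 2), because the Galilean boost commutes with $\psi(0)$.

If $m'\ne m$, consider the component of $Xe_{n,m}$ at total level $k$ in this block. Its squared norm is $|x_0|^2$ times the coefficient of $z^k$ in $(1-z)^{-\gamma_+^2-\gamma_-^2}$. The sum over $k\le R$ grows like $|x_0|^2R^{2h+2K(m-m')^2}$. By (4.7) it is $O(R^{2h})$, so $x_0=0$. ∎

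We can now prove the main result. Let $E_L^0$ be the lowest eigenvalue of (1.1) at $J=0$. For a trigonometric polynomial $f$ put $f_L(x)=f(2\pi x/L)$ and
$$\mathcal O_L(f)=\frac{L^{2h-1}}{\mathcal A^2}\int_0^Lf_L\,\psi_1^*\psi_2\,dx,\qquad\mathcal O(f)=\frac1{2\pi}\int_0^{2\pi}f:\!e^{i\beta\varphi}\!:ds,$$
$$\Pi_L(f)=\frac\beta2\int_0^Lf_L\,(\psi_1^*\psi_1-\psi_2^*\psi_2)\,dx,\qquad\Pi(f)=\int_0^{2\pi}f\,\Pi\,ds .$$

**Theorem 4.7.** *Let $0<c<\infty$ and $g\in\mathbb R$. Assume that*
$$\frac{\mathcal A^2}{2\pi v}\,J_L\,L^{2-\frac1{2K}}\longrightarrow g,\qquad\text{and put}\qquad\widehat H_L=\frac L{2\pi v}\big(H_{J_L}-E_L^0\big).$$
*There are unitaries $\mathcal J_L:\mathcal H_L\to\mathcal H_\infty$ such that, for $z>0$ sufficiently large and $L\to\infty$, the following properties hold.*

1) *$\mathcal J_L(\widehat H_L+z)^{-1}\mathcal J_L^*\to(H_\infty+z)^{-1}$ in norm.*

2) *$\mathcal J_L(\widehat H_L+z)^{-1}\mathcal O_L(f)(\widehat H_L+z)^{-1}\mathcal J_L^*\to(H_\infty+z)^{-1}\mathcal O(f)(H_\infty+z)^{-1}$ in norm.*

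3) *$\mathcal J_L\Pi_L(f)\mathcal J_L^*\Phi\to\Pi(f)\Phi$ for every finite vector $\Phi$.*

*Proof.* We first work along a subsequence as in Proposition 4.6. In $\mathfrak h\otimes\mathfrak h$ impose $n_1=-n_2=n$, and set
$$a_l=(\alpha_l^{(1)}-\alpha_l^{(2)})/\sqrt2,\qquad b_l=(\alpha_l^{(1)}+\alpha_l^{(2)})/\sqrt2,$$
and likewise for the barred oscillators. This identifies the resulting space with $\mathcal H_\infty$. Choose unitaries $\mathcal J_L$ which, for each fixed pair of labels and all large $L$, map the product of the two Bethe vectors to that pair. We suppress $\mathcal J_L$ from the notation.

Let $\mathcal D_L=\mathcal K_L\otimes1+1\otimes\mathcal K_L$. Then
$$\widehat H_L=\mathcal D_L-2\kappa_0+o(1)-(g+o(1))\big(\mathcal O_L(1)+\mathcal O_L(1)^*\big),$$
where each $o(1)$ is a number. By Lemma 4.1, 2), $\mathcal D_L^{-1}$ converges in norm to a compact operator $\mathcal D^{-1}$. Since $\beta^2=2\pi/K$, the operator $\mathcal D-2\kappa_0$ is (1.2) at $g=0$.

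In the product $X^*\otimes X$ formed from (4.10), the oscillators $b_l,\bar b_l$ cancel. As $1/\sqrt{2K}=\beta/\sqrt{4\pi}$, what remains is $:\!e^{i\beta\varphi(0)}\!:$. Translating with the momenta (2.3) gives $:\!e^{i\beta\varphi(s)}\!:$ with $\omega=m_2-m_1$. Hence all matrix elements of $\mathcal O_L(f)$ converge to those of $\mathcal O(f)$.

Next we claim that
$$\|1(\mathcal D_L\le R)\,\mathcal O_L(f)\,1(\mathcal D_L\le R)\|\lesssim R^{2h}\qquad\text{for all }R\ge1 .$$
For $R\le L$ this follows from (4.7), applied to each gas. For $R\ge L$ it follows from $\|\int f_L\psi_1^*\psi_2\|\lesssim L$.

Since $K>1$, we can fix $\sigma$ with $2h<\sigma<\frac12$. Summing over pairs of dyadic shells gives
$$\|\mathcal D_L^{-\sigma}\mathcal O_L(f)\mathcal D_L^{-\sigma}\|\lesssim\sum_{i,i'\ge0}2^{2h\max(i,i')-\sigma(i+i')}<\infty.\tag{4.12}$$
The limit $\mathcal O(f)$ inherits this bound.

Consider $B_L(f)=(\mathcal D_L+z)^{-1/2}\mathcal O_L(f)(\mathcal D_L+z)^{-1/2}$. By (4.12) its norm is $O(z^{2\sigma-1})$. It differs from its compression to the finite-dimensional subspace $\mathcal D_L\le R$ by $O(R^{\sigma-1/2})$, uniformly in $L$. Convergence of the matrix elements therefore implies that $B_L(f)$ converges in norm.

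For large $z$ and bounded real $g'$,
$$\big(\mathcal D_L+z-g'(\mathcal O_L(1)+\mathcal O_L(1)^*)\big)^{-1}=(\mathcal D_L+z)^{-1/2}\big(1-g'(B_L(1)+B_L(1)^*)\big)^{-1}(\mathcal D_L+z)^{-1/2}.$$
This proves 1) and 2). Property 3) follows from (4.10) and (4.11).

The limiting operators on $\mathcal H_\infty$ do not depend on the subsequence. Properties 1)–3) are countably many conditions, so they can be measured by a single distance. The infimum of that distance over all unitaries tends to zero along a subsequence of every sequence. Hence it tends to zero as $L\to\infty$. ∎

**Corollary 4.8.** *Under the hypotheses of Theorem 4.7, let $E_k(L)$ and $\epsilon_k$ be the $k$-th eigenvalues of $H_{J_L}$ and $H_\infty$, counted with multiplicity. For every $k$,*
$$E_k(L)=E_L^0+\frac{2\pi v}L\,\epsilon_k+o(1/L).$$
*Moreover, after conjugation by $\mathcal J_L$, every finite product of operators $e^{-it\widehat H_L}$ and $e^{i\Pi_L(f)}$, with $t$ and $f$ real, converges strongly to the corresponding product of $e^{-itH_\infty}$ and $e^{i\Pi(f)}$.*

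*Proof.* The resolvents are compact and converge in norm. This gives the convergence of the eigenvalues and the strong convergence of the unitary groups. Finite vectors are a core for $\Pi(f)$, so property 3) gives the strong convergence of $e^{i\Pi_L(f)}$. ∎

## 5 Appendix

### 5.1 Proof of Lemma 4.1

**STEP I)** Fix a Bethe vector. Write $\xi=\xi_\lambda$, $\Lambda=\xi^{-1}$ and $s_\pm=\xi(\pm q)$. The definition of the dressing, together with $\sum_j\theta'(t-\lambda_j)=2\pi\xi'(t)-L$, gives the exact identity
$$\sum_jf(\lambda_j)=\frac L{2\pi}\int_{-q}^qf^{\rm dr}+\sum_{s\in I}f^{\rm dr}(\Lambda(s))-\int_{s_-}^{s_+}f^{\rm dr}(\Lambda(s))\,ds.\tag{5.1}$$

Let $\mathcal S$ be the set of points of $\mathbb Z+\frac{N+1}2$ in $(s_-,s_+)$, and take $f=t^2-\mu$. The function $\varepsilon\circ\Lambda$ vanishes at $s_\pm$. For all $N$ we have $\xi'\ge L/2\pi$ and $|\xi''|\le\xi'/c$. So the derivative of $\varepsilon\circ\Lambda$ has supremum and total variation $O(1/L)$ on $[s_-,s_+]$. The Euler–Maclaurin formula gives
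$$\sum_j(\lambda_j^2-\mu)+p(\mu)L=\sum_{s\in I\triangle\mathcal S}|\varepsilon(\Lambda(s))|+O(1/L).\tag{5.2}$$
The error is uniform in the state, in $L>0$, and locally in $\mu$. This proves 1).

**STEP II)** Suppose that the eigenvalue $E\gtrsim1/L$ of $\mathsf H$ is at most $\delta_0$. Since $\xi'\lesssim L+N$, (5.2) yields
$$|I\triangle\mathcal S|^2\lesssim1+\sum_{s\in I\triangle\mathcal S}{\rm dist}(s,\{s_-,s_+\})\lesssim E(L+N).$$
From (5.1) with $f=1$ we get $|N-L|\lesssim1+|I\triangle\mathcal S|$. Hence $N\lesssim L$, and 3) follows.

For small $\delta_0$, every point of $I\triangle\mathcal S$ is close to exactly one of $s_\pm$. Move the points of $I$ inwards at each edge until they form a block of consecutive lattice points. This writes $I$ in the form (2.3). Put $Q_\pm=N/2\pm(m-s_\pm)$. The sum of distances above equals $\ell_++\ell_-+\frac12(Q_+^2+Q_-^2)+O(1)$. Therefore
$$\Sigma:=1+\ell_++\ell_-+Q_+^2+Q_-^2\lesssim EL .$$

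**STEP III)** For smooth $f$, the $k$-th derivative of $f^{\rm dr}\circ\Lambda$ is $O(L^{-k})$. In (5.1) apply the midpoint rule to the block and Taylor's formula at the edges:
$$\sum_jf(\lambda_j)=\frac L{2\pi}\int_{-q}^qf^{\rm dr}+\sum_\pm\Big[f^{\rm dr}(\pm q)Q_\pm\pm\frac{(f^{\rm dr})'(\pm q)}{\xi'(\pm q)}\Big(\ell_\pm+\frac{Q_\pm^2}2-\frac1{24}\Big)\Big]+O\Big(\frac{\Sigma^2}{L^2}\Big).$$
Take $f=\theta'(t-\cdot)$ and use $\int f^{\rm dr}=\int fZ$. This gives
$$\xi'(t)=LZ(t)/2\pi+O(\sqrt\Sigma),\tag{5.3}$$
and the same for derivatives in $t$. Next take $f=t^2-\mu$, $f=1$ and $f=t$, and compare the last result with (2.3). With $\kappa_0=C_0/(2\pi v)-\frac1{12}>0$ we obtain
$$E=\frac{2\pi v}L\Big(\kappa_0+\ell_++\ell_-+\frac{Q_+^2+Q_-^2}2\Big)+O(E^2),\tag{5.4}$$
$$Q_++Q_-=\frac n{\sqrt K}+O(\Sigma/L),\qquad Q_+-Q_-=\frac{4\pi m}{v\sqrt K}+O(\Sigma/L).\tag{5.5}$$
In particular, if $EL$ is bounded, the label lies in a finite set.

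Inequality (4.1) is trivial on a Bethe vector with $E\ge2v/a$. Otherwise $E\le\delta_0$, and (2.3) and (5.4) give
$$v|e^{iaP}-1|\le2\pi va(\ell_++\ell_-)/L\le a(1+CE)E.$$
This proves 4).

**STEP IV)** It remains to check that a fixed label has $E=O(1/L)$. For $e_{n,0}$ we have $s_-=-s_+$, so one of the sets $I,\mathcal S$ contains the other. Then (5.1) with $f=1$, together with $Z\ge1$, gives $|I\triangle\mathcal S|=O(1)$.

To reach the other labels, subtract the Bethe equations for two sets $I,I'$ of equal size. The differences $d_j=\lambda'_j-\lambda_j$ satisfy
$$Ld_j+\sum_k\vartheta_{jk}(d_j-d_k)=2\pi(I_j'-I_j),\qquad\vartheta_{jk}=\vartheta_{kj}\ge0.\tag{5.6}$$
Multiplying by ${\rm sgn}\,d_j$ and summing, we get
$$\sum_j|\lambda_j'-\lambda_j|\le\frac{2\pi}L\sum_j|I_j'-I_j|.\tag{5.7}$$
Hence $s_\pm=\pm N/2+O(1)$ for every fixed label, and (5.2) gives $E=O(1/L)$.

The boost from $e_{0,0}$ to $e_{0,1}$ costs exactly $4\pi^2/L$. Comparison with (5.4) and (5.5) gives $vK=2\pi$. Properties 2) and 5) follow. ∎

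### 5.2 Proof of Lemma 4.2

Put $D_\lambda=\det G_\lambda/\prod_j2\pi\xi_\lambda'(\lambda_j)$. By (5.3), for a fixed label $D_\lambda$ converges to the Fredholm determinant of $1-\theta'/2\pi$ on $[-q,q]$. This limit is positive, since the integral operator has norm less than one.

*Proof of 1).* By momentum conservation we may assume that $e$ and $e'$ have the same $(n,m)$ and different momenta. Let $\lambda$ and $\nu$ be their roots. We must show that $\langle\nu,\psi^*\psi(0)\lambda\rangle=O(L^{-r})$.

By (5.7), $\sum|\lambda_j-\nu_j|\lesssim1/L$. Consequently:

- the first ratio in (2.4) is bounded;
- both Gaudin determinants are comparable to $\prod_j2\pi\xi_\lambda'(\lambda_j)$;
- $|V_j|=1+O(1/L)$ and $\arg V_j=\pi(\xi_\nu-\xi_\lambda)(\lambda_j)=O(1/L)$.

Multiply $(M+w\mathbf 1^T)^T$ by the Cauchy matrix with entries $(\nu_k-\lambda_j)^{-1}$. Using (2.5) and $R(\nu_k)=0$, we find $\mathcal C\,|\det(M+w\mathbf 1^T)|=|\det B|$, where
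$$B_{jk}=\frac{2\,{\rm Im}V_j}{\lambda_j-\nu_k}+2\,{\rm Im}\frac{V_j}{\nu_k-\lambda_j+ic}+1 .$$
Accidental coincidences $\lambda_j=\nu_k$ are handled by continuity in $c$.

If $\lambda_j$ and $\nu_k$ have the same quantum number, then $\arg V_j=\pi(\xi_\nu(\lambda_j)-\xi_\nu(\nu_k))$, and so $B_{jk}=2\pi\xi'_\lambda(\lambda_j)+O(1)$. Otherwise $|\lambda_j-\nu_k|\gtrsim1/L$, and $B_{jk}=O(1)$.

After a permutation of its columns, $B$ is thus a diagonal matrix with $r$ zero entries, plus a matrix with bounded entries. Expand in the principal minors of the latter and use Hadamard's inequality:
$$\frac{|\det B|}{\prod_j2\pi\xi_\lambda'(\lambda_j)}\le\sum_{k\ge0}\frac{N^k}{k!}\Big(\frac{C\sqrt{k+r}}L\Big)^{k+r}\lesssim L^{-r}.$$

*Proof of 2).* Let $\lambda$ and $\nu$ be the roots of $e_{n,0}$ and $e_{n-1,0}$.

**STEP I)** For $j<N$, the differences $\nu_j-\lambda_j$ satisfy (5.6) with right side $\pi+\theta(\lambda_j-\lambda_N)>0$. By the minimum principle they are positive. Reflection then gives $\lambda_j<\nu_j<\lambda_{j+1}$. Hence $w_j>0$ and $\sum w_j=1$.

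Let $\varrho=\sum\delta_{\lambda_j}-\sum\delta_{\nu_k}$ and
$$F(t)=\tfrac12+\xi_\lambda(t)-\xi_\nu(t)=\tfrac12+\frac1{2\pi}\int\theta(t-s)\,d\varrho(s),\qquad F_j=F(\lambda_j).$$
The distribution function of $\varrho$ takes only the values $0$ and $1$. So $F$ has bounded derivatives, and the $F_j$ lie in a compact subinterval of $(0,1)$ that does not depend on $L$.

The map $\xi_\nu+N/2$ sends $\nu_k$ to $k$, and $\lambda_j$ to $x_j:=j-F_j$. Therefore $(\nu_j-\lambda_j)/(\lambda_{j+1}-\lambda_j)=F_j+O(1/L)$. For smooth $f$ this gives
$$\int f\,d\varrho=f(q)-\int_{-q}^qf'F+O(1/L).$$
Thus $F$ solves a fixed contractive integral equation up to $O(1/L)$. It converges with all its derivatives, and $\varrho$ converges as a distribution. By Lemma 4.1, 5),
$$F_1=\frac1{2\sqrt K}+O(1/L),\qquad1-F_N=\frac1{2\sqrt K}+O(1/L).\tag{5.8}$$

**STEP II)** The matrix $\mathsf Q={\rm diag}(w)\,\Theta\,{\rm diag}(y)^{-1}$ has column sums one. Computing the adjugate of $M=(1-\mathsf Q)\,{\rm diag}(y)$, we find
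$$\det(M+w\mathbf 1^T)=\frac{\det{}'(1-\mathsf Q)}{w\cdot y}\prod_jy_j,\qquad y_j=2|V_j|\sin\pi F_j,$$
where $\det'$ omits the zero eigenvalue.

Put
$$S(s,t)=\log\frac{\xi_\nu(s)-\xi_\nu(t)}{L(s-t)}+\frac12\log\big((s-t)^2+c^2\big).$$
Changing variables by $\xi_\nu+N/2$ in $\mathcal C$ turns (2.4) into
$$|\langle\nu,\psi(0)\lambda\rangle|^2=\frac{2\pi}{cL}\;e^{-\iint S\,d\varrho\,d\varrho}\;\prod_j\frac{\xi_\nu'(\lambda_j)}{\xi_\lambda'(\lambda_j)}\;\frac{\det'(1-\mathsf Q)^2}{(w\cdot y)^2D_\lambda D_\nu}\;\mathcal T^2,\tag{5.9}$$
where $\mathcal T=\mathcal C\big(x,(1,\dots,N-1)\big)\prod_j\pi^{-1}\sin\pi F_j$.

By Step I and (5.3), the exponential and the product in (5.9) have positive limits. The probability measure $\sum w_j\delta_{\lambda_j}$ converges weakly, because its Stieltjes transform $R(z)$ converges. Hence $w\cdot y$ has a positive limit.

Let $\mathsf Q_1$ be the rank-one eigenprojection of $\mathsf Q$ at the eigenvalue $1$. Then $\det'(1-\mathsf Q)=\det(1-\mathsf Q+\mathsf Q_1)$ is a Fredholm determinant with respect to that measure, with a uniformly convergent continuous kernel. So it converges too. Its limit is positive, for three reasons:

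- $\mathsf Q$ has nonnegative eigenvalues, since $\theta'$ is positive definite;
- ${\rm Tr}\,\mathsf Q$ is bounded;
- $\mathsf Q$ has a uniform spectral gap by Doeblin's condition, since $\Theta_{jk}\asymp1$.

**STEP III)** Define
$$g_k(s,t)=\log\Big(1+\frac{st}{(k+s)(k-t)}\Big)=\frac{st}{k^2}+O(k^{-3}).$$
The expansion also holds for derivatives, and $\sum_kg_k(s,s)=-\log\frac{\sin\pi s}{\pi s}$. Adjoining the point $N$ to $(1,\dots,N-1)$, we get
$$\log\mathcal T=\log F_N+\sum_{k=1}^{N-1}\log\Big(1+\frac{F_{N-k}}k\Big)+\sum_{i<j}g_{j-i}(F_i,F_j)-\sum_j\sum_{k\ge1}g_k(F_j,F_j).$$
The last two sums together equal
$$\sum_{i<j}\Big[g_{j-i}(F_i,F_j)-\tfrac12g_{j-i}(F_i,F_i)-\tfrac12g_{j-i}(F_j,F_j)\Big]-\frac12\sum_j\Big(\sum_{k\ge j}+\sum_{k>N-j}\Big)g_k(F_j,F_j).$$

By Step I, $F_j$ is a function of $j/N$ that converges in $C^2$. The square bracket is
$$-\frac{(F_i-F_j)^2}{2(j-i)^2}+O\Big(\frac{|F_i-F_j|}{(j-i)^3}\Big).$$
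Its sum converges, by Riemann sums and dominated convergence. Also $\sum_{k\ge j}g_k(s,s)=s^2/j+O(j^{-2})$. It follows that
$$2\log\mathcal T=(2F_N-F_N^2-F_1^2)\log N+\text{const}+o(1).$$

By (5.8), the total power of $L$ in (5.9) is $-(1-F_N)^2-F_1^2=-2h+O(1/L)$. None of the limits above depends on $n$. ∎

### 5.3 Proof of Lemma 4.3

We use localization in Fock space [DG]. If $\sum_i\chi_i^2=1$, let $\mathcal V$ be the second quantization of the isometry $u\mapsto(\chi_iu)_i$. Let $H_i$ be the Lieb–Liniger Hamiltonian of the $i$-th factor. Then
$$\mathcal V^*H_i\mathcal V=\int\big(\partial(\chi_i\psi)^*\partial(\chi_i\psi)+c\chi_i^4\psi^{*2}\psi^2\big),\qquad\sum_i\mathcal V^*H_i\mathcal V\le H+\rho\Big(\sum_i\chi_i'^2\Big).\tag{5.10}$$

**STEP I)** For a unit interval $\Delta$, let $N_\Delta$ be the number of particles in $\Delta$, and let $H_\Delta=\int_\Delta(\partial\psi^*\partial\psi+\psi^{*2}\psi^2)$.

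Two particles in an interval of length $1/k\le1$ have Neumann energy $\gtrsim k$. Averaging over pairs, $n\ge2$ particles have energy $\gtrsim kn$. This is the local exclusion principle; compare [LS]. Dividing $\Delta$ into $k$ pieces gives $H_\Delta\gtrsim k(N_\Delta-k)$. Optimizing $k$ for each value of $N_\Delta$ gives $N_\Delta^2\lesssim H_\Delta+1$.

Now take $\chi_1=\frac12e^{-{\rm dist}(\cdot,\Delta)}$ and $\chi_2=(1-\chi_1^2)^{1/2}$, and use $\mathsf H\ge0$ on the second factor. Since $1-\chi_2^4\ge\chi_1^2$ and $|\chi_i'|\lesssim\chi_1$, the first identity in (5.10) gives
$$\mathsf H\ge\int\chi_1^2\big(\tfrac12\partial\psi^*\partial\psi+c\,\psi^{*2}\psi^2-C\psi^*\psi\big).$$
Sum over unit intervals and absorb the last term with the quadratic bound just proved. We obtain
$$H_\Delta+N_\Delta^2\lesssim\mathsf H+1.\tag{5.11}$$
The Sobolev inequality now gives the bound on $\psi^*\psi(x)$. The Cauchy–Schwarz inequality gives the first bound in (4.2).

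**STEP II)** A function of scale $\tau$ is a sum of pieces supported in arcs of length $O(\tau)$, with summable amplitudes. For the second bound in (4.2) we may therefore assume that $U$ is one such piece, and that $\tau$ is large.

Cover the support of $U$ by $O(\tau^{1/3})$ arcs of lengths $L_i\asymp\tau^{2/3}$. Cover the rest of the ring by at most one further arc. Let consecutive arcs overlap in unit intervals, and choose the $\chi_i$ accordingly. Let $U_i$ be a value of $U$ on the $i$-th arc, with $U_i=0$ on the further arc. Put $\eta=\pm\tau^{-1/3}$.

Regard each arc as a ring of length $L_i$, and apply Lemma 4.1, 1) with $\mu'=\mu+\eta U_i$. Since $p'(\mu)=1$, (5.10) gives
$$H-\mu N-\eta\,\rho\Big(\sum_iU_i\chi_i^2\Big)+\rho\Big(\sum_i\chi_i'^2\Big)\ge-p(\mu)L-\eta\int U-C\tau^{1/3}.$$
By (5.11),
$$\rho\Big(\sum_i\chi_i'^2\Big)\lesssim\tau^{1/3}(\mathsf H+1),\qquad\rho\Big(\Big|U-\sum_iU_i\chi_i^2\Big|\Big)\lesssim\tau^{2/3}(\mathsf H+1).$$
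Dividing by $|\eta|$ completes the proof. ∎
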